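\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\numberwithin{equation}{section}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\ve}{\varepsilon}
\newcommand{\R}{\mathbb R}

\begin{document}

\title[Uniqueness under Ricci curvature bounds]{Uniqueness and non-uniqueness of Ricci flow under Ricci curvature bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study uniqueness of complete Ricci flows when the initial curvature grows like $d^m$ and only the Ricci curvature is controlled at positive times. Uniqueness holds if $m<2$ and $|\Ric|\le\epsilon(n,m)/t$, and also if $m=2$ and the Ricci curvature is bounded. The exponent $2$ is optimal: for every $m>2$ and every dimension $n\ge7$, we construct two different complete Ricci flows with bounded Ricci curvature and the same initial metric.
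\end{abstract}

\maketitle

\section{Introduction}

A Ricci flow with initial metric $g_0$ on a manifold $M^n$ is a smooth solution of
$$\partial_tg=-2\Ric(g(t)),\qquad g(0)=g_0 .$$
It is called complete if every $g(t)$ is complete. Hamilton \cite{H} proved short-time existence and uniqueness for closed $M$. For complete metrics of bounded curvature, existence is due to Shi \cite{S}, and uniqueness among solutions of bounded curvature to Chen and Zhu \cite{CZ}. On surfaces no curvature assumption is needed \cite{T}.

In higher dimensions, Kotschwar \cite{K1} used an energy method to treat uniformly equivalent flows with $|\Rm|\le C(1+d_0(x,p))^2t^{-\gamma}$, $\gamma<1/2$. Here $p$ is a fixed point and $d_0$ is the distance of $g_0$. In \cite{K2} he found an energy involving the full curvature of only one flow. Lee \cite[Theorem 1.2]{L1} proved uniqueness when
\begin{equation}\label{growth}
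|\Rm(g_0)|\le C_0(1+d_0(x,p))^m
\end{equation}
and both flows satisfy $|\Rm|\le\epsilon(m)/t$. He also showed that smallness is needed only for the Ricci curvature, provided that $|\Rm|\le K/t$ for some $K$. Later he proved that the last bound alone suffices \cite{L2}. Most recently, Huang and Peng \cite{HP} obtained short-time uniqueness among all complete flows when $g_0$ has Ricci curvature bounded below and a uniformly positive injectivity radius.

We ask whether $\Rm$ can be replaced by $\Ric$ in the hypothesis that \cite{L1} places on the flows. The answer depends on $m$. Our first result contains \cite[Theorem 1.2]{L1} and \cite[Theorem 1.1]{L2}.

\begin{thm}\label{main1}
Let $g(t)$ and $\tilde g(t)$ be complete Ricci flows on $M\times[0,T]$ with initial metric $g_0$. Suppose that for some $\alpha>0$,
$$\Ric(g(t))\le\frac\alpha t,\qquad \Ric(\tilde g(t))\le\frac\alpha t,\qquad |\Rm(g(t))|\le\frac{\alpha(1+d_0(x,p))^2}{t}.$$
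Then $g(t)=\tilde g(t)$ on $[0,T]$.
\end{thm}

When $m\le2$, the full curvature need not be controlled for either flow.

\begin{thm}\label{main2}
There is $C_n>0$ with the following property. Let $m,\epsilon\ge0$ satisfy $m(1+C_n\epsilon)\le2$, and let $g_0$ satisfy \eqref{growth}. If $g(t)$ and $\tilde g(t)$ are complete Ricci flows on $M^n\times[0,T]$ with initial metric $g_0$ and
$$|\Ric(g(t))|\le\frac\epsilon t+C_0,\qquad \Ric(\tilde g(t))\le\frac{C_0}t,$$
then $g(t)=\tilde g(t)$ on $[0,T]$.
\end{thm}

The main work of the paper is to show that the exponent $2$ in both theorems is optimal, even for flows with bounded Ricci curvature.

\begin{thm}\label{main3}
Let $n\ge7$ and $m>2$. On $M=\R^{n-5}\times S^1\times S^2\times S^2$ there are two complete Ricci flows $g(t)$, $\tilde g(t)$, $t\in[0,T]$, with the same initial metric, both satisfying
$$|\Ric|\le C,\qquad |\Rm|\le C(1+d_0(x,p))^m\qquad\text{on }M\times[0,T],$$
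which do not agree on any interval $[0,\tau]$, $\tau>0$.
\end{thm}

These flows are uniformly equivalent to $g_0$. For any $\epsilon>0$ they satisfy $|\Ric|\le\epsilon/t$ once $T$ is shortened. The second is the pull-back of the first by an isometry of $g_0$, so a complete flow with bounded Ricci curvature can lose a symmetry. We know of no earlier example of non-uniqueness with bounded Ricci curvature.

\begin{cor}
Let $n\ge7$ and $m\ge 0$. Complete $n$-dimensional Ricci flows with bounded Ricci curvature are unique for all initial metrics satisfying \eqref{growth} if and only if $m\le2$.
\end{cor}

For $n\le3$ the Ricci tensor controls the curvature, so there is no such example. We do not decide whether one exists for $4\le n\le6$, nor whether Theorem \ref{main2} holds for $m=2$ and small $\epsilon>0$.

\section{Uniqueness of Ricci flow}

Manifolds are connected, and $|\Ric|$ is the operator norm. We write $d_t$, $B_t$, $d\mu_t$ for the distance, balls and volume measure of $g(t)$. A complete flow has scalar curvature at least $-n/(2t)$ by \cite[Corollary 2.3]{C}. Hence $\Ric\le\alpha/t$ implies $|\Ric|\le\alpha/t$ after enlarging $\alpha$. We use Shi's local derivative estimates and two further facts.

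\begin{enumerate}
\item[(F1)] (\cite[Lemma 8.3]{P}) If $g(t)$ is complete and $\Ric\le\alpha/t$, then $d_s\le d_t+C_n\sqrt{\alpha t}$ for $0\le s\le t$.
\item[(F2)] (\cite[Corollary 3.2]{C}) Let $g(t)$, $t\in[0,S]$, be complete. If $|\Rm(g(0))|\le r^{-2}$ on $B_0(x,r)$ and $|\Rm(g(t))|\le4/t$ on $B_t(x,r)$ for all $t\in(0,S]$, then $|\Rm(g(t))|\le C_nr^{-2}$ on $B_t(x,r/2)$ for all $t\le S$.
\end{enumerate}

\subsection{Estimates on curvature}
Let $\varrho(x,t)$ be the supremum of all $r\le1$ such that $|\Rm(g(t))|\le r^{-2}$ on $B_t(x,r)$. It is $1$-Lipschitz with respect to $d_t$. The next lemma is a local form of an observation of Wang \cite{W}; see also \cite{KMW}.

\begin{lma}\label{double}
There are $\delta_n,c_n\in(0,\frac1{10})$ such that a complete flow with $e^{-\delta_n}g(s)\le g(t)\le e^{\delta_n}g(s)$ for all $t\in[s,s']$ satisfies $\varrho(x,t)\ge c_n\varrho(x,s)$ for these $t$.
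\end{lma}

\begin{proof}
After translating and scaling, $s=0$ and $|\Rm(g(0))|\le1$ on $B_0(x,1)$. It suffices to bound $(1-d_0(x,y))^2|\Rm|(y,t)$ on this ball by a dimensional constant.

Suppose that its maximum, attained at $(y_i,t_i)$, tends to infinity along a sequence of flows with $\delta_n$ replaced by $\delta_i\to0$. Rescale so that $|\Rm|(y_i,t_i)=1$. There are then $L_i\to\infty$ such that $|\Rm|\le4$ on $B_0(y_i,L_i)\times[0,t_i]$, and $|\Rm|\le L_i^{-2}$ on this ball at time $0$. By (F2), $t_i>1$ for large $i$.

Pull the flows back to the ball of radius $\sqrt{L_i}$ in $T_{y_i}M$ by the exponential map of $g(0)$. The pull-backs of $g(0)$ converge uniformly to the Euclidean metric, and hence so do those of $g(t_i)$. The latter are therefore non-collapsed, and all their curvature derivatives are bounded by Shi's estimates. A subsequence converges in the smooth Cheeger--Gromov sense, necessarily to $\R^n$. This contradicts $|\Rm|(y_i,t_i)=1$.
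\end{proof}

\begin{lma}\label{poly}
If a complete flow on $M\times[0,T]$ satisfies \eqref{growth} and $|\Ric|\le\epsilon/t+C_0$, then
$$|\Rm|(x,t)\le C(1+d_0(x,p))^{m(1+C_n\epsilon)}.$$
\end{lma}

\begin{proof}
We have $|\Ric|\le\alpha/t$ for some $\alpha$. Lemma \ref{double} thus applies on each interval $[qt,t]$, where $q=e^{-\delta_n/2\alpha}$. We first show that for some $L$,
\begin{equation}\label{early}
|\Rm|(y,t)\le1/t\qquad\text{whenever }L\sqrt t\le\varrho(y,0).
\end{equation}

Let $(y,t)$ violate \eqref{early}, and let $l\le L$ be a large dimensional constant. If $|\Rm(g(s))|\le1/s$ on $B_s(y,l\sqrt t)$ for all $s\le qt$, then (F2) and Lemma \ref{double} give $|\Rm|(y,t)\le C_n/(l^2t)\le1/t$, which is false. So there is a point $(y',t')$ with $t'\le qt$ and $|\Rm|(y',t')>1/t'$. By (F1) it can be taken with $d_0(y,y')\le l'\sqrt t$, where $l'=l+C_n\sqrt\alpha$.

Choose $L=l'/(1-\sqrt q)$. Then $\varrho(y',0)\ge(L-l')\sqrt t\ge L\sqrt{t'}$, so $(y',t')$ also violates \eqref{early}. Repeating this gives a sequence in a compact subset of $M\times[0,T]$ along which the curvature is unbounded. This proves \eqref{early}.

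Let $r=\varrho(x,0)\ge c(1+d_0(x,p))^{-m/2}$. By \eqref{early}, (F1) and (F2), we have $\varrho(x,t)\ge cr$ for $t\le cr^2$. The rest of $[0,T]$ splits into at most $C+C_n\epsilon\log(1/r)$ intervals on which Lemma \ref{double} applies. Hence $\varrho(x,t)\ge cr^{1+C_n\epsilon}$.
\end{proof}

\subsection{Evolution of the energy}
Following Kotschwar \cite{K1}, put
$$h=g-\tilde g,\qquad A=\Gamma-\tilde\Gamma,\qquad S=\Rm-\widetilde{\Rm},$$
with curvature tensors of type $(1,3)$. Norms and integrals refer to $g(t)$.

\begin{lma}\label{energy}
Let $g,\tilde g$ be Ricci flows on $U\times[s,s+\tau]$, both lying between $\lambda^{-1}g(s)$ and $\lambda g(s)$, with $|\Rm|+|\widetilde{\Rm}|\le Q$ and $|\tilde\nabla\widetilde{\Rm}|\le Q^{3/2}$. Let $w\ge\sqrt\tau$, and suppose that the $w$-neighborhood $\Omega^w$ of an open set $\Omega$, measured in $g(s)$, is relatively compact in $U$. Then $\mathcal E=Q^2|h|^2+Q|A|^2+|S|^2$ satisfies
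$$\sup_t\int_\Omega\mathcal E+\int_s^{s+\tau}\!\!\int_\Omega|\nabla S|^2\le Ce^{CQ\tau}\Big(\int_{\Omega^w}\mathcal E(s)+e^{-w^2/C\tau}\sup_t\int_{\Omega^w}\mathcal E\Big),$$
where $C=C(n,\lambda)$.
\end{lma}

\begin{proof}
Scale so that $Q=1$. The evolution equations in \cite{K1} give a tensor $F$ with $|F|\le C(|h|+|A|)$ such that
\begin{gather*}
|\partial_th|\le C|S|,\qquad |\partial_tA|\le C(|h|+|A|+|\nabla S|),\\
|\partial_tS-\Delta S-\operatorname{div}F|\le C(|h|+|A|+|S|).
\end{gather*}
For a compactly supported Lipschitz function $\phi$, integration by parts yields
$$\frac d{dt}\int\mathcal E\phi^2+\int|\nabla S|^2\phi^2\le\int\mathcal E\big(C\phi^2+C|\nabla\phi|^2+2\phi\,\partial_t\phi\big).$$
With $d=d_s(\cdot,\Omega)$, take $\phi=\chi e^{-\eta}$, where
$$\chi=\min\{1,2(1-d/w)_+\},\qquad \eta=\frac{d^2}{C_1(s+2\tau-t)}.$$
For large $C_1$, the term containing $\partial_t\eta$ absorbs the one containing $|\nabla\eta|^2$. On the support of $\nabla\chi$ we have $\eta\ge w^2/(8C_1\tau)$ and $|\nabla\chi|^2\le C/\tau$. Gronwall's inequality finishes the proof.
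\end{proof}

\subsection{Energy argument}
The two flows are not known to be equivalent. We therefore argue by induction over shrinking balls, a device also used in \cite{L2}.

\begin{proof}[Proof of Theorem \ref{main1}]
By (F1), the hypotheses persist if we restart at a time up to which the flows agree. So it is enough to prove equality on some interval $[0,\tau]$. Assume that $|\Ric|\le\alpha/t$ for both flows, and let $q=e^{-\delta_n/2\alpha}$. For small $\tau$, large $R$ and $j\ge0$, put
$$t_j=q^j\tau,\qquad \Omega_j=B_{t_j}\big(p,R(2-q^{j/4})\big),\qquad \eta_j=\exp(-R^2/\sqrt{t_j}).$$
The constants $c,C$ below do not depend on $\tau,R,j$. By (F1), $\Omega_j\subset B_0(p,3R)$. Also $\Omega_{j+1}$ contains the $3w_j$-neighborhood of $\Omega_j$ in $g(t_{j+1})$, where $w_j=cRq^{j/4}$.

Let $\Theta_j$ denote any quantity of the form $\exp(CR^2+CR/\sqrt{t_j})$, and let $\nu=1/(n+2)$. We have $w_j^2/t_j=c^2R^2/\sqrt{\tau t_j}$ and $\eta_{j+1}/\eta_j=\exp(-cR^2/\sqrt{t_j})$. Hence, for any given $C$, if $\tau$ is small and $R$ is large,
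\begin{equation}\label{absorb}
e^{-w_j^2/Ct_j}\le\eta_{j+1},\qquad \Theta_j\eta_{j+1}\le\eta_j,\qquad \Theta_j\eta_{j+1}^\nu\le\eta_j^\nu .
\end{equation}
We claim that for every $j$,
\begin{equation}\label{Hj}
\begin{gathered}
|h|+|A|+|S|\le\eta_j^\nu\quad\text{on }\Omega_j\times[t_{j+1},t_j],\\
\int_{\Omega_j}(|h|^2+|A|^2+|S|^2)\,d\mu_{t_j}\le\eta_j .
\end{gathered}
\end{equation}
Letting $R\to\infty$ will then prove the theorem.

Both flows are smooth on the compact set $\overline{B_0(p,5R)}\times[0,T]$. Lemma \ref{energy} with $s=0$, followed by interpolation, gives $|h|+|A|+|S|\le C_Re^{-1/(C_Rt)}$ on $B_0(p,3R)$. So \eqref{Hj} holds for large $j$.

Assume \eqref{Hj} for $j+1$, and put $s=t_{j+1}$. On $\Omega_{j+1}\times[t_{j+2},s]$ the two metrics agree up to a factor $2$, and $|\widetilde{\Rm}|\le CR^2/s$. Lemma \ref{double} extends this bound to time $t_j$, with a larger constant, at points whose distance from $\partial\Omega_{j+1}$ exceeds $w_j/2$. Shi's estimates then give
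$$|\nabla^i\Rm|+|\tilde\nabla^i\widetilde{\Rm}|\le Q^{1+i/2},\qquad i=0,1,2,\qquad Q=CR^2/s,$$
on a neighborhood of $\overline{\Omega_j^{2w_j}}\times[s,t_j]$. There both metrics are equivalent to $g(s)$ with a universal constant.

Let $S_1=\nabla\Rm-\tilde\nabla\widetilde{\Rm}$. Then
\begin{equation}\label{S1}
|\partial_tA|\le C|S_1|+CQ^{3/2}|h|,\qquad |S_1|\le|\nabla S|+CQ|A|.
\end{equation}
The first inequality gives $|A|\le\Theta_j$. Since $\nabla-\tilde\nabla=A$, the tensors $h,S,S_1$ and their first derivatives are also bounded by $\Theta_j$.

The volume of $B_t(p,1)$ is bounded above and below uniformly in $t$. By volume comparison, for $t\in[s,t_j]$ the set $\Omega_{j+1}$ has volume at most $\Theta_j$. Balls of radius $r\le1$ centered in it have volume at least $r^n/\Theta_j$. Lemma \ref{energy} and \eqref{absorb} now give, with $\Omega=\Omega_j^{w_j}$,
\begin{equation}\label{L2}
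\sup_{[s,t_j]}\int_{\Omega}(|h|^2+|A|^2+|S|^2)+\int_s^{t_j}\!\!\int_{\Omega}|S_1|^2\le\Theta_j\eta_{j+1}.
\end{equation}

Suppose that a tensor $X$ satisfies $|X|+|\nabla X|\le\Theta_j$ on $\Omega$, and let $x\in\Omega_j$. Then $|X|\ge|X(x)|/2$ on a ball in $\Omega$ of radius $|X(x)|/\Theta_j$. Therefore $|X(x)|\le\Theta_j(\int_\Omega|X|^2)^\nu$. Applying this to $h,S,S_1$, and using H\"older's inequality in time, we obtain
$$|h|+|S|+\int_s^{t_j}|S_1|\,dt\le\Theta_j\eta_{j+1}^\nu\qquad\text{on }\Omega_j\times[s,t_j].$$
By \eqref{S1} and the induction hypothesis, $|A|$ obeys the same bound. With \eqref{L2} and \eqref{absorb}, this proves \eqref{Hj}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Lemma \ref{poly} gives $|\Rm(g(t))|\le C(1+d_0(x,p))^2$. Apply Theorem \ref{main1}.
\end{proof}

\section{Non-uniqueness with bounded Ricci curvature}

It suffices to treat $n=7$ and then take products with Euclidean space. Fix $m>2$. Let $Y=S^2\times S^2$ carry the sum $g_Y=g_1+g_2$ of the unit round metrics. Write
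$$M=Z\times Y,\qquad Z=\R^2\times S^1,$$
with coordinate $y\in\R/2\pi\mathbb Z$ on the circle. Let $\sigma$ exchange the two spheres, and let $\iota$ be the reflection $y\mapsto-y$. We construct a flow in which the two spheres have equal radii at first and different radii later.

The building block is an Einstein black hole with a very small horizon $Y$. It is unstable under changing the ratio of the two radii, as found by Gibbons and Hartnoll \cite{GH}. On its product with a circle, perturbations proportional to $\sin y$ grow only while the circle is long enough relative to the horizon, as in the Gregory--Laflamme instability \cite{GL}. Ricci flow expands the black hole and fixes the circle, so the growth stops at a time that we can choose.

A sequence of such blocks carries a perturbation in from infinity without letting it become large. A cascade through scales also underlies the non-uniqueness result of Coiculescu and Palasek \cite{CP} for the Navier--Stokes equations.

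We shall choose a small $T\le1$, then a small $\delta$, and then a large integer $k_0$. Constants $c,C$ may depend on $m$, and on $T$ once it is fixed, but never on $k_0$.

\subsection{The model flows}
For small $\ve>0$ let $f=1+\rho^2-\ve^3(1+\ve^2)\rho^{-3}$ on $[\ve,\infty)$, and put
$$g_\ve=\frac{d\rho^2}f+\frac{4f}{f'(\ve)^2}\,d\theta^2+\frac{\rho^2}3g_Y,\qquad \theta\in\R/2\pi\mathbb Z .$$
This is a smooth complete metric on $N=\R^2\times Y$ with $\Ric=-5g_\ve$; see \cite{B}. From the formula, its injectivity radius is at least $c\ve$ and $|\nabla^i\Rm|\le C_i(1+\rho^{-2-i})$.

\begin{lma}\label{mode}
There are $\mu\in[c\ve^{-2},6\ve^{-2}]$ and a smooth radial function $\varphi:N\to[0,1]$, supported in $\{\rho<2\}$ and with maximum $1$, such that
$$|(\Delta+6\rho^{-2}-\mu)\varphi|\le C\ve^{-1},\qquad |\nabla^i\varphi|\le C_i\ve^{-i},$$
and $\varphi\ge c$ wherever $6\rho^{-2}\ge\mu/2$.
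\end{lma}

\begin{proof}
Let $\mu\le6\ve^{-2}$ be the largest Dirichlet eigenvalue of $\Delta+6\rho^{-2}$ on $\{\rho<3\}$. On radial functions, $\Delta\xi=\rho^{-4}(\rho^4f\xi')'$. The constant in Hardy's inequality $\int\xi'^2\rho^4\ge\frac94\int\xi^2\rho^2$ is optimal and less than $3$. So some $\xi\in C_c^\infty(1,\infty)$ satisfies $\int(6\rho^{-2}\xi^2-2\xi'^2)\rho^4>0$. Since $f\le2$ for $\rho\le1$, the test function $\xi(\rho/\ve)$ gives $\mu\ge c\ve^{-2}$.

Normalize the positive eigenfunction to have maximum $1$. The maximum is attained where $6\rho^{-2}\ge\mu$, hence where $\rho\le C\ve$. The Harnack inequality and interior estimates at scale $\ve$ give the lower bound and the derivative bounds. Finally, multiply by a fixed cutoff function of $\rho$ equal to $1$ on $\{\rho\le1\}$.
\end{proof}

For $k\ge k_0$ put
$$V_k=2^{mk},\qquad \ve_k=V_k^{-1/2},\qquad t_k=\frac T2+\frac1k,\qquad s(t)=1+10t .$$
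Let $\mu_k,\varphi_k$ be given by Lemma \ref{mode} for $\ve=\ve_k$. The $k$-th model is the Ricci flow
\begin{equation}\label{model}
s(t)g_{\ve_k}+b_k^2\,dy^2\quad\text{on }N\times S^1,\qquad b_k^{-2}=\mu_k/s(t_k).
\end{equation}
Its Ricci curvature is bounded by $5$, and $b_k$ is comparable to $\ve_k$.

\subsection{An approximate solution}
On $\{\rho\ge1\}$, the initial metric of \eqref{model} has the form
$$dx^2+e^{2f_0(x)}d\theta^2+e^{2f_1(x)}dy^2+e^{2f_2(x)}g_Y,\qquad x\ge0 .$$
Here $|f_i|\le C(k+x)$, all derivatives of the $f_i$ are uniformly bounded, and $f_2>0$ for large $x$. Multiply the $f_i$ by $\zeta(x/2^k)$, where $\zeta$ is a fixed cutoff function equal to $1$ on $[0,1]$ and to $0$ on $[\frac32,\infty)$. Then cut the manifold at $x=2^{k+1}$. We call the resulting compact piece the $k$-th pocket, and $\{\rho\le2\}$ its core.

From the standard product $\R^2\times S^1\times Y$, remove the part over the unit disc centered at $(2^k,0)$, for each $k\ge k_0$. Attach the $k$-th pocket there through a neck independent of $k$. This gives a complete metric on $M$. Let $d$ be its distance from a point over the origin. On the $k$-th pocket $d$ is comparable to $2^k$, and the volume of this pocket is at most $e^{C2^k}$.

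Now replace each set $\{\rho<1\}$ by a cylindrical end, extending the $f_i$ to be constant for $x\le-1$. The new metric is complete, with uniform bounds on the curvature and all its derivatives. By \cite{S} and \cite[Theorem 3.29]{MT}, it has a Ricci flow $\hat g(t)$ with such bounds on a uniform time interval. By \cite{CZ} this flow keeps all the symmetries.

On $\{0<x<2^k\}$, the flows $\hat g(t)$ and \eqref{model} have the same initial metric. Apply Lemma \ref{energy} with $w=2^{k-2}$ and interpolate. On $\{|x-2^{k-1}|\le1\}$, the difference of the two flows is at most $C_ie^{-c4^k}$ in every $C^i$ norm. Join them there by a cutoff function of $x$, keeping \eqref{model} on the side of the core.

We obtain metrics $\bar g(t)$ on $M$, $t\in[0,T]$, of the form
$$\bar g=\bar g_{\R^2}+b^2dy^2+a^2g_Y ,$$
where $a,b$ are functions on $\R^2\times[0,T]$. They have the following properties.
\begin{enumerate}
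\item[(a)] $|\partial_t\bar g|+|\Ric(\bar g)|\le C$, and $\bar g$ equals \eqref{model} on the $k$-th core.
\item[(b)] Outside the sets $\{\rho<1\}$, we have $a\ge c$, and $\Rm$, $\partial_t\bar g$ and all their derivatives are uniformly bounded.
\item[(c)] Near each point, $\bar g$ has uniformly bounded geometry of every order at the scale $\ell=c(1+d)^{-m/2}$.
\item[(d)] The error $E=-2\Ric(\bar g)-\partial_t\bar g$ is supported in the pockets. On the $k$-th pocket its $C^i$ norm is at most $C_ie^{-c4^k}$.
\end{enumerate}
From now on, derivatives and norms refer to $\bar g(t)$.

On the planar part, take a large multiple of $(1+|\cdot|^2)^{1/2}$. Modify it to be constant near each neck, and extend it as a constant over each pocket. This gives a function $\psi$ on $\R^2$, comparable to $1+d$, with bounded derivatives and with $\int_Me^{-\psi}d\mu_t\le C$. Every fixed power of $\ell^{-1}$ is at most $Ce^\psi$.

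Let $I=[T/8,T)$. Write $|H|_i$ for the scale-invariant parabolic $C^{i,1/2}$ norm of a tensor $H$ on the part in $M\times I$ of a backward parabolic ball of radius $\ell$. Put
$$\|H\|_X=\sup_{M\times I}e^{3\psi}|H|_2,\qquad \|F\|_{X'}=\sup_{M\times I}e^{5\psi}|F|_0 .$$

The Ricci--DeTurck equation for $g=\bar g+H$ is
$$\partial_tg=-2\Ric(g)+\mathcal L_Wg,\qquad W^l=g^{ij}(\Gamma^l_{ij}-\bar\Gamma^l_{ij}).$$
By \cite[Lemma 2.1]{S} it can be written as
\begin{equation}\label{DT}
(\partial_t-\Delta_L)H=E+Q(H).
\end{equation}
Here $\Delta_L$ is the Lichnerowicz Laplacian. The term $Q(H)$ is a sum of contractions $H*\nabla^2H$, $\nabla H*\nabla H$ and $\Rm*H*H$, with coefficients depending smoothly on $H$. Consequently,
\begin{equation}\label{small}
\|Q(H)\|_{X'}\le C\|H\|_X^2\ \text{ for small }\|H\|_X,\qquad \lim_{k_0\to\infty}\|E\|_{X'}=0 .
\end{equation}

\subsection{A right inverse of the linearized operator}
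The operator $\Delta_L$ is not bounded above on $M$, so we do not prescribe initial data for it. A right inverse exists because $s(t)\Delta_L$ is non-increasing in time on the cores. The proof uses a weighted identity of the kind found in Agmon and Nirenberg \cite{AN}.

\begin{lma}\label{inverse}
If $T$ is small, independently of $k_0$, then $P=\partial_t-\Delta_L$ has a bounded linear right inverse $\mathcal G$ on $L^2(M\times(0,T),e^{8\psi}d\mu_tdt)$. It commutes with $SO(3)\times SO(3)$, $\sigma$ and $\iota$. If $F$ vanishes for $t\le T/4$, then $\|\mathcal GF\|_X\le C\|F\|_{X'}$.
\end{lma}

\begin{proof}
Identify the $L^2$ spaces of the metrics $\bar g(t)$ with that of $\bar g(0)$, using Uhlenbeck's bundle isometries and the factor $(d\mu_t/d\mu_0)^{1/2}$. By (a), this changes $\partial_t$ by a bounded term of order zero. It turns $\Delta_L$ into a family of symmetric operators $L(t)$.

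Let $M'$ be the complement of the cores. By (b), integration by parts against a cutoff function gives, for compactly supported $w$,
\begin{equation}\label{cacc}
\int_{M'}|\nabla w|^2\le C\|Lw\|\|w\|+C\|w\|^2 .
\end{equation}
On the $k$-th core, the integrand of the quadratic form of $s(t)L(t)$ is a time-independent expression minus $s(t)b_k^{-2}|\partial_yw|^2$. Its time derivative is thus non-positive. On $M'$ this derivative is at most $C(|\nabla w|^2+|w|^2)$, by (b). Together with \eqref{cacc}, this gives
\begin{equation}\label{Ldot}
\langle\dot Lw,w\rangle\le C\|Lw\|\|w\|+C\|w\|^2 .
\end{equation}

Let $v$ be smooth with compact support in $M\times(0,T)$. For $\Lambda>0$ put
$$\Phi=e^{\Lambda t^2/2-4\psi},\qquad w=\Phi v,\qquad D=L-\Lambda t .$$
Since $\psi$ is constant on each core,
$$|\Phi P^*v+\partial_tw+Dw|\le C|w|+C\mathbf 1_{M'}|\nabla w| .$$
With norms now taken over space and time, integration by parts in $t$ gives
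$$\|\partial_tw+Dw\|^2=\|\partial_tw\|^2+\|Dw\|^2+\Lambda\|w\|^2-\langle\dot Lw,w\rangle .$$
Use \eqref{cacc}, \eqref{Ldot} and $\|Lw\|\le\|Dw\|+\Lambda T\|w\|$. We find
$$\|Dw\|^2+\Lambda\|w\|^2\le2\|\Phi P^*v\|^2+\|Dw\|^2+C(1+\Lambda T)\|w\|^2,$$
with $C$ independent of $\Lambda$ and $T$. Fix $T$ with $CT\le\frac14$, and take $\Lambda=4C$. Then
$$\|e^{-4\psi}v\|\le C\|e^{-4\psi}P^*v\| .$$

Apply the Riesz theorem to the functional $P^*v\mapsto\langle F,v\rangle$. It gives a weak solution of $PH=F$ with $\|e^{4\psi}H\|\le C\|e^{4\psi}F\|$. Let $\mathcal GF$ be the solution of least norm. This choice is linear and respects the symmetries.

Finally, $\|e^{4\psi}F\|\le C\|F\|_{X'}$. Interior Schauder estimates at scale $\ell$ bound $|\mathcal GF|_2$ by $Ce^{-4\psi}\|F\|_{X'}$ times a fixed power of $\ell^{-1}$. This proves the last assertion.
\end{proof}

\subsection{A scalar solution with zero initial data}
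The difference between the two radii will satisfy an equation $\mathcal Pv=0$ on $Z\times I$, where
\begin{equation}\label{scalar}
\mathcal P=\partial_t-\Delta-2a^{-2}-\mathcal Q,\qquad \mathcal Qv=q_2*\nabla^2v+q_1*\nabla v+q_0v .
\end{equation}
Here $\Delta$ is the Laplacian of $\bar g$, acting on functions independent of $Y$. We assume that $\mathcal Q$ commutes with $\iota$ and that
\begin{equation}\label{coef}
|q_2|_1+|q_1|_1+|q_0|_0\le\delta_0e^{-2\psi},
\end{equation}
where $\delta_0$ is a fixed small constant ensuring uniform parabolicity. Let $z_0=(0,\pi/2)\in\R^2\times S^1$.

\begin{lma}\label{cascade}
For each large $k_0$ there is $C_*$ such that every such $\mathcal P$ has a solution $v$, odd in $y$, with
$$v=0\ \text{ for }t\le T/2,\qquad v(z_0,3T/4)=1,\qquad \|v\|_X\le C_* .$$
\end{lma}

\begin{proof}
A subscript $+$ on a subset of $Z$ denotes its part with $0<y<\pi$.

\emph{Step 1. Barriers on the cores.} Let $\varphi_k^\pm=k^3\varphi_k\pm1$, and let $\Delta_k$ be the Laplacian of $g_{\ve_k}$. Wherever $\varphi_k^\pm\ge0$, Lemma \ref{mode} gives
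\begin{align*}
\pm(\Delta_k+6\rho^{-2}-\mu_k)\varphi_k^\pm&\le Ck^3V_k^{1/2}+6\rho^{-2}-\mu_k\\
&\le Ck^{-3}V_k\varphi_k^\pm-1 .
\end{align*}
Indeed, the middle expression is at most $-1$ where $6\rho^{-2}\le\mu_k/2$. Elsewhere it is at most $CV_k$, while $\varphi_k^\pm\ge ck^3$.

The terms of positive order in $\mathcal Q(\varphi_k^\pm\sin y)$ add up to a $C^1$ function which is odd in $y$. It therefore vanishes at $y=0,\pi$. Hence \eqref{coef} gives $|\mathcal Q(\varphi_k^\pm\sin y)|\le Ce^{-\psi}|\sin y|$.

On the $k$-th core we have $2a^{-2}=6/(s\rho^2)$. Put
$$\lambda_k(t)=\mu_k\big(s(t)^{-1}-s(t_k)^{-1}\big).$$
For $0<y<\pi$ we conclude that
\begin{align}
\mathcal P(\varphi_k^+\sin y)&\ge(-\lambda_k-Ck^{-3}V_k)\,\varphi_k^+\sin y,\label{super}\\
\mathcal P(\varphi_k^-\sin y)&\le(-\lambda_k+Ck^{-3}V_k)\,\varphi_k^-\sin y\quad\text{where }\varphi_k^-\ge0.\label{sub}
\end{align}

\emph{Step 2. Approximating solutions.} Let $Z^k\subset Z$ be the compact region over the planar disc of radius $\frac32\cdot2^k$, including the pockets of index at most $k$. For $K>k_0+1$, solve $\mathcal Pv_K=0$ on $Z^K\times[T/4,T)$ with zero boundary values. As initial value take $\sin y$ times a nonzero, nonnegative bump function near the origin of $\R^2$. Then $v_K$ is odd in $y$ and positive in the interior of $Z^K_+$. Multiply it by a constant so that $v_K(z_0,3T/4)=1$.

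We claim that for $k_0<k<K$,
\begin{equation}\label{inner}
v_K\le e^{-cV_k/k^4}\sin y\qquad\text{on }Z^{k+1}_+\times[t_{k+1},t_k].
\end{equation}

On $Z^{k+2}$ the operator $\mathcal P$ has uniformly controlled coefficients at scale $\ve_k$. Any two points of this region are joined by a chain of $CN_k$ balls of radius $c\ve_k$, where $N_k=2^k/\ve_k$. The assumption $m>2$ enters through
\begin{equation}\label{m>2}
N_k\ve_k^2=2^{(1-m/2)k}=o(k^{-2}),\qquad N_k=o(V_kk^{-4}).
\end{equation}
We use the parabolic Harnack inequality along such a chain. At its start we use the Carleson estimate, and at its end the Hopf lemma. The Carleson estimate bounds a nonnegative solution, near a Lipschitz boundary on which it vanishes, by its value at an interior point at a later time \cite{G}.

For $z\in Z^{k+2}\cap Z_+^K$ and $t\in[T/2,t_{k-1}]$ we obtain
\begin{equation}\label{harnack}
v_K(\cdot,t')\ge e^{-CN_k}v_K(z,t)\sin y\quad\text{on }Z^{k-1}_+,\qquad t'=t+CN_k\ve_k^2 .
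\end{equation}

Suppose now that $t\le t_k$, and let $t''=(t_k+t_{k-1})/2$. By \eqref{m>2}, $t''-t'\ge ck^{-2}$. Moreover $\lambda_{k-1}\ge ck^{-2}V_k$ on $[t',t'']$. Apply \eqref{sub} and the maximum principle on $\{\varphi_{k-1}^->0\}_+$. This gives
$$v_K(\cdot,t'')\ge e^{cV_k/k^4-CN_k}\,v_K(z,t)\,\varphi_{k-1}^-\sin y$$
on that set. Use \eqref{harnack} again, starting from a maximum point of $\varphi_{k-1}\sin y$, and then the Harnack inequality near $z_0$. The result is
$$1=v_K(z_0,3T/4)\ge e^{cV_k/k^4-CN_k}\,v_K(z,t).$$
By \eqref{m>2}, $|v_K|\le e^{-cV_k/k^4}$ on $(Z^{k+2}\cap Z^K)\times[T/2,t_k]$. Schauder estimates give a bound of the same form for $\partial_yv_K$ on $Z^{k+1}\times[t_{k+1},t_k]$. Since $v_K$ vanishes at $y=0,\pi$, this proves \eqref{inner}.

\emph{Step 3. A global bound.} For a constant $\Gamma$ depending on $k_0$, let
$$\bar v=e^{\Gamma t-4\psi}\Big(1+\sum_jj^3\varphi_j\Big)\sin y .$$
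Outside the cores, $\mathcal P\bar v\ge0$ on $Z_+$ for large $\Gamma$. This follows from $\Delta\sin y=-b^{-2}\sin y$, from (b) and from the bounds on $\psi$, with $\mathcal Q$ treated as in Step 1.

On the $j$-th core, $\mathcal P\bar v\ge0$ for $t\ge t_{j-1}$ by \eqref{super}, because then $-\lambda_j\ge cj^{-2}V_j$. By enlarging $\Gamma$, we make the same inequality hold at all times for $j=k_0,k_0+1$. Thus $\bar v$ is a supersolution on $Z^K_+\times[t_K,T)$ outside the sets in \eqref{inner}.

On those sets $v_K\le\bar v$, since $\psi\le C2^k$ on $Z^{k+1}$. They include the whole slice $Z^K_+\times\{t_K\}$. The maximum principle gives
$$0\le v_K\le\bar v\le C(k_0)e^{-3\psi}\qquad\text{on }Z_+^K\times[t_K,T).$$

A subsequence of the $v_K$ converges to a solution $v$ on $Z\times(T/2,T)$, with $|v|\le C(k_0)e^{-3\psi}$ and $v(z_0,3T/4)=1$. By \eqref{inner}, $v\to0$ locally uniformly as $t\downarrow T/2$. Its extension by zero is therefore a solution on $Z\times I$. Schauder estimates give $\|v\|_X\le C_*$.
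\end{proof}

\subsection{Fixed point argument}

\begin{proof}[Proof of Theorem \ref{main3}]
All tensors below are invariant under $SO(3)\times SO(3)$. The symmetric two-tensors that are odd under $\sigma$ are exactly those of the form
$$\hat v=v\,a^2(g_1-g_2),$$
with $v$ a function on $Z$. They are trace-free and divergence-free, so $\Delta_L\hat v$ is the linearization of $-2\Ric$ in the direction $\hat v$.

For a metric $g=g_Z+a_1^2g_1+a_2^2g_2$, the Ricci tensor along the $i$-th sphere is $(1-a_i^2\Delta_g\log a_i)g_i$. Hence
\begin{equation}\label{odd}
\begin{split}
(\partial_t-\Delta_L)\hat v&=\big[\partial_tv-\Delta v+2v(\partial_t-\Delta)\log a\big]^{\wedge}\\
&=\big[\partial_tv-\Delta v-2a^{-2}v-E_Yv\big]^{\wedge},
\end{split}
\end{equation}
where $E_Ya^2g_Y$ is the component of $E$ along $Y$.

Let $\mathcal K$ be the set of pairs $(h,u)$ with $\|h\|_X,\|u\|_X\le\delta$, where $h$ is a symmetric two-tensor invariant under $\sigma$ and $\iota$, and $u$ is a function which is odd in $y$ and vanishes for $t\le T/2$. This set is convex. It is compact for locally uniform convergence of derivatives up to parabolic order two.

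For $(h,u)\in\mathcal K$, the parts of $Q(h+\hat u)$ that are even and odd under $\sigma$ are
$$Q^\pm=\tfrac12\big(Q(h+\hat u)\pm Q(h-\hat u)\big).$$
Both $\sigma$ and $\iota$ take $h+\hat u$ to $h-\hat u$. So $Q^+$ is invariant under both, and the formula
$$\widehat{\mathcal Qv}=E_Y\hat v+\frac12\int_{-1}^1DQ(h+r\hat u)[\hat v]\,dr$$
defines a scalar operator commuting with $\iota$. It satisfies $\widehat{\mathcal Qu}=E_Y\hat u+Q^-$. By (c) and (d), it also satisfies \eqref{coef} when $\delta$ is small and $k_0$ is large. Let $\mathcal P_{h,u}$ be the corresponding operator \eqref{scalar}.

Fix a cutoff function $\chi(t)$ that vanishes for $t\le T/4$ and equals $1$ for $t\ge3T/8$. Put
$$h'=\mathcal G\big(\chi(E+Q^+)\big).$$
By \eqref{small} and Lemma \ref{inverse}, $\|h'\|_X\le C(\|E\|_{X'}+\delta^2)$. Choose $\delta$ and then $k_0$ so that this is at most $\delta$.

Assign to $(h,u)$ the set of all $(h',v)\in\mathcal K$ with
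$$\mathcal P_{h,u}v=0,\qquad v(z_0,3T/4)=\delta/C_* .$$
This set is convex, and it is nonempty by Lemma \ref{cascade}. The assignment has closed graph. Indeed, along a convergent sequence in $\mathcal K$, the coefficients of $\mathcal P_{h,u}$ converge locally uniformly. The tensors $Q^+$ converge in the weighted space of Lemma \ref{inverse}, by dominated convergence.

By the Kakutani--Fan theorem \cite{F}, a set-valued self-map of a compact convex set in a locally convex space has a fixed point if its graph is closed and its values are nonempty and convex. Let $(h,u)$ be a fixed point. By \eqref{odd}, $H=h+\hat u$ solves \eqref{DT} for $t\ge3T/8$. It is smooth for $t>3T/8$ by parabolic regularity.

Since $|H|_2\le Ce^{-3\psi}$, properties (a) and (c) show that $\bar g+H$ is complete and that
$$|\Ric(\bar g+H)|\le C,\qquad |\Rm(\bar g+H)|\le C(1+d)^m,\qquad |W|\le C .$$
The vector field $-W$ therefore generates diffeomorphisms $\Psi_t$ with $\Psi_{T/2}=\mathrm{id}$, which move points a bounded distance. By symmetry they act only on $Z$. So
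$$g(t)=\Psi_t^*(\bar g+H)(t),\qquad \tilde g(t)=\sigma^*g(t),\qquad t\in[T/2,3T/4],$$
are complete Ricci flows with the required curvature bounds.

They agree at $t=T/2$, where $u=0$. They differ at $t=3T/4$, because $u(z_0,3T/4)\ne0$. Taking the infimum of the times at which they differ as the new initial time completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AN} S. Agmon and L. Nirenberg, \emph{Lower bounds and uniqueness theorems for solutions of differential equations in a Hilbert space}, Comm. Pure Appl. Math. 20 (1967).

\bibitem{B} D. Birmingham, \emph{Topological black holes in anti-de Sitter space}, Classical Quantum Gravity 16 (1999).

\bibitem{C} B.-L. Chen, \emph{Strong uniqueness of the Ricci flow}, J. Differential Geom. 82 (2009).

\bibitem{CZ} B.-L. Chen and X.-P. Zhu, \emph{Uniqueness of the Ricci flow on complete noncompact manifolds}, J. Differential Geom. 74 (2006).

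\bibitem{CP} M. Coiculescu and S. Palasek, \emph{Non-uniqueness of smooth solutions of the Navier--Stokes equations from critical data}, preprint (2025).

\bibitem{F} K. Fan, \emph{Fixed-point and minimax theorems in locally convex topological linear spaces}, Proc. Nat. Acad. Sci. U.S.A. 38 (1952).

\bibitem{G} N. Garofalo, \emph{Second order parabolic equations in nonvariational form: boundary Harnack principle and comparison theorems for nonnegative solutions}, Ann. Mat. Pura Appl. 138 (1984).

\bibitem{GH} G. Gibbons and S. Hartnoll, \emph{Gravitational instability in higher dimensions}, Phys. Rev. D 66 (2002).

\bibitem{GL} R. Gregory and R. Laflamme, \emph{Black strings and $p$-branes are unstable}, Phys. Rev. Lett. 70 (1993).

\bibitem{H} R. Hamilton, \emph{Three-manifolds with positive Ricci curvature}, J. Differential Geom. 17 (1982).

\bibitem{HP} S. Huang and Z. Peng, \emph{Pseudolocality and strong uniqueness for complete Ricci flows}, arXiv:2610.18364.

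\bibitem{K1} B. Kotschwar, \emph{An energy approach to the problem of uniqueness for the Ricci flow}, Comm. Anal. Geom. 22 (2014).

\bibitem{K2} B. Kotschwar, \emph{Short-time persistence of bounded curvature under the Ricci flow}, Math. Res. Lett. 24 (2017).

\bibitem{KMW} B. Kotschwar, O. Munteanu and J. Wang, \emph{A local curvature estimate for the Ricci flow}, J. Funct. Anal. 271 (2016).

\bibitem{L1} M.-C. Lee, \emph{On the uniqueness of Ricci flow}, arXiv:1706.06848.

\bibitem{L2} M.-C. Lee, \emph{Uniqueness of Ricci flow with scaling invariant estimates}, arXiv:2503.20292.

\bibitem{MT} J. Morgan and G. Tian, \emph{Ricci flow and the Poincar\'e conjecture}, Clay Math. Monographs 3, 2007.

\bibitem{P} G. Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

\bibitem{S} W.-X. Shi, \emph{Deforming the metric on complete Riemannian manifolds}, J. Differential Geom. 30 (1989).

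\bibitem{T} P. Topping, \emph{Uniqueness of instantaneously complete Ricci flows}, Geom. Topol. 19 (2015).

\bibitem{W} B. Wang, \emph{On the conditions to extend Ricci flow (II)}, Int. Math. Res. Not. (2012).

\end{thebibliography}

\end{document}
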